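# A proof of the Proudman–Stewartson asymptotics for the flow between rotating spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the asymptotic description, derived formally by Proudman (1956) and Stewartson (1966), of the steady viscous flow between two concentric spheres rotating rapidly at slightly different rates. As the Ekman number $E$ tends to zero, we obtain the geostrophic limit, the free shear layers of widths $E^{1/4}$, $E^{2/7}$ and $E^{1/3}$, the amplitude $E^{1/28}$ on the tangent cylinder, and the $E^{2/5}\times E^{1/5}$ equatorial Ekman layer. These results hold for the Navier–Stokes equations with Rossby number up to $cE^{3/4}$. For the linear problem we also prove a three-term torque law. One step is uniqueness in the energy space for the equatorial layer equations, which Rax left open.

## 1. Introduction

Fix $b>1$ and let $\Omega=\{1<r<b\}\subset\mathbb R^3$, with cylindrical coordinates $(s,\vartheta,z)$. In the frame of the outer sphere the velocity solves
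$$
\begin{gathered}
\mathrm{Ro}\,u\cdot\nabla u+2e_z\times u+\nabla p=E\Delta u,\qquad \operatorname{div}u=0,\\
u|_{r=1}=se_\vartheta,\qquad u|_{r=b}=0 .
\end{gathered}\tag{1}
$$
The classical Proudman–Stewartson problem is the case $\mathrm{Ro}=0$. We call a field *symmetric* if it is invariant under rotations about the axis and under reflection in $z=0$. We write such flows as
$$
\mathbf u[\omega,f]=-s\,\partial_zf\,e_s+s\omega\,e_\vartheta+(s\partial_sf+2f)\,e_z .
$$
The angular velocity $\omega$ is even in $z$, and the stream function $s^2f$ is odd.

### Previous results

Proudman [7] found the interior flow formally. It is discontinuous across the tangent cylinder $s=1$. Stewartson [10] resolved the discontinuity by matched asymptotics into three nested shear layers. They meet the inner sphere in an equatorial layer governed by
$$
2(\partial_t+t\partial_y)v=\partial_y^4\psi,\qquad 2(\partial_t+t\partial_y)\psi=-\partial_y^2v\qquad(y>0).\tag{2}
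$$
Marcotte, Dormy and Soward [6] extended these expansions and solved (2) numerically.

Rigorous Ekman layer theory covers flat walls [2, 4], a cylinder with anisotropic viscosity [1], and certain curved topographies [3, 5]. Rousset [9] treated a ball under an assumption on the data near the equator. Rax [8] proved existence for (2) in the energy space. He proved uniqueness under the extra assumption $v,\psi\in L^2$, which his solutions are not known to satisfy. To my knowledge, neither Proudman's limit nor any of Stewartson's layers had been justified for (1).

### New results

We pose (2) for $t\in\mathbb R$, with $v$ even and $\psi$ odd in $t$. This is Rax's quarter-plane problem, his case (I), after reflection. Indeed, the even part of a test function for the second equation is admissible in his formulation. The odd part of a test function for the first is $O(|t|)$, so it can be cut off near $t=0$.

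**Theorem 1.** *Let $(v,\psi)$ be a distributional solution of (2) with these parities. If $\partial_yv,\partial_y^2\psi\in L^2$ and $v=\psi=\partial_y\psi=0$ on $y=0$, then $v=\psi=0$.*

*Moreover, (2) has exactly one solution $(V,\Psi)$ with these parities such that $V=1$ and $\Psi=\partial_y\Psi=0$ on $y=0$, and*
$$
\partial_y\big(V+i\partial_y\Psi-e^{-(1+i)y\sqrt t}\big)\in L^2(\{y>0,\ t>0\}).\tag{3}
$$

The main theorem uses the following profiles and constants from the formal theory [6, 7, 10]:
$$
\kappa_i=(1-s^2)^{-1/4}\mathbf 1_{s<1},\qquad \kappa_o=(1-s^2/b^2)^{-1/4},\qquad G_0=\frac{\kappa_i}{\kappa_i+\kappa_o},
$$
$$
H=\sqrt{b^2-1},\quad k=\frac{b^{1/4}}{H^{3/4}},\quad L=(2H^4E^2)^{1/7},\quad \gamma=\Big(\frac72\Big)^{1/7}\frac{\Gamma(4/7)}{\Gamma(3/7)}\,\frac{b^{1/4}}{H^{5/28}} .
$$
Let $\mathcal K$ be the bounded solution of $\mathcal K''=\xi^{-1/4}\mathcal K$ on $\xi>0$ with $\mathcal K(0)=1$. It is a multiple of $\xi^{1/2}K_{4/7}(\frac87\xi^{7/8})$, so $-\mathcal K'(0)=(4/7)^{1/7}\Gamma(3/7)/\Gamma(4/7)$. Define $S(X,z)$ for $0<z<H$ by its Fourier transform in $X$:
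$$
\widehat S(\xi,z)=\widehat{S_0}(\xi)\,\frac{\sinh(|\xi|^3(H-z)/2)}{\sinh(|\xi|^3H/2)},\qquad S_0(X)=-\tfrac12(2|X|)^{-1/4}\mathbf 1_{X<0}.
$$

**Theorem 2.** *There is $c=c(b)>0$ such that, for small $E$ and $|\mathrm{Ro}|\le cE^{3/4}$, problem (1) has a symmetric solution $u=\mathbf u[\omega,f]$ with*
$$
E^{1/2}\|\nabla(u-u^a)\|_{L^2}+E^{1/4}\|u-u^a\|_{L^2}\le C(b)\,E^{61/140}.\tag{4}
$$
*Here $u^a$ is the quasi-geostrophic flow with Ekman layers constructed in Section 4. If $|\mathrm{Ro}|\le cE$, then $u$ is the only weak solution. As $E\to0$, with any admissible $\mathrm{Ro}=\mathrm{Ro}(E)$, the following hold.*

**(a) Proudman's flow.** $\|u-sG_0e_\vartheta\|_{L^2(\Omega)}^2=(2\pi H/k+o(1))E^{1/4}$.

**(b) The $E^{1/4}$ layer.** $\omega(1+E^{1/4}\xi,z)\to e^{-k\xi}$ *in* $L^2_{\rm loc}((0,\infty)\times(0,H))$.

**(c) The $E^{2/7}$ layer.** $\dfrac{1-\omega(1-L\xi,z)}{\gamma E^{1/28}}\to\mathcal K(\xi)$ *in the same space.*

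**(d) The $E^{1/3}$ layer.** $\dfrac{f(1+E^{1/3}X,z)}{\gamma E^{19/42}}\to S(X,z)$ *in* $\mathcal D'(\mathbb R\times(0,H))$.

**(e) The equatorial layer.** *In the variables $r=1+E^{2/5}y$, $z/r=E^{1/5}t$,*
$$
\Big(\frac{1-\omega}{\gamma E^{1/28}},\ \frac{f}{\gamma E^{61/140}}\Big)\to(1-V,\Psi)\quad\text{in }L^2_{\rm loc}(\{y>0\}).
$$

**(f) The torque.** *If $\mathrm{Ro}=0$, the torque $\mathcal T=-E\int_{r=1}s^2\partial_r\omega\,dS$ satisfies*
$$
\frac{\mathcal T}{4\pi}=E^{1/2}\!\int_0^1\!\frac{s^3\,ds}{(1-s^2)^{1/4}+(1-s^2/b^2)^{1/4}}+(bH)^{1/4}\big(E^{3/4}-\gamma E^{11/14}\big)+o(E^{11/14}).
$$

The Reynolds number $|\mathrm{Ro}|/E$ may tend to infinity in (a)–(e). In that range we claim neither stability nor global uniqueness.

The square of the error in (4) has exactly the size of the energy of the equatorial layer. The rescaled error is therefore bounded in Rax's energy space, and Theorem 1 identifies the limit. The $E^{1/3}$ layer is smaller than this error, and we recover it by duality.

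**Notation.** We fix a smooth even function $0\le\theta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Implicit constants do not depend on $E$ or $\mathrm{Ro}$. We put
$$
x=s-1,\quad A=E^{1/28},\quad z_0=E^{1/5},\quad \ell_0=E^{2/5},\quad \varepsilon=A\ell_0=E^{61/140}.
$$

## 2. Uniqueness for the equatorial layer

We prove the first assertion of Theorem 1. It implies uniqueness of $(V,\Psi)$. Existence is proved in Section 6.

Use the coordinates $X=y-t^2/2$ and $t$, in which the transport operator is $\partial_t$. Extend $v,\psi$ by zero to $y<0$. For large dyadic $R$ let $B_R=\{|X|\le2R,\ |t|\le2R^3\}$. Let $e_R$ be the $L^2$ norm of $(v_X,\psi_{XX})$ outside $\{|X|<R,\ |t|<R^3\}$, so that $e_R\downarrow0$. Constants in this section may depend on the total energy.

Fix $\rho\in C_c^\infty(1,2)$ with integral one, and put $\langle g\rangle_R(t)=\int g(RX,t)\rho(X)\,dX$. The equations hold on the whole half-plane $X>0$. Hence
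$$
\begin{aligned}
|\partial_t\langle\psi\rangle_R|+R|\partial_t\langle\psi_X\rangle_R|&\lesssim R^{-3/2}\|v_X(t)\|_{L^2(R,2R)},\\
|\partial_t\langle v\rangle_R|&\lesssim R^{-5/2}\|\psi_{XX}(t)\|_{L^2(R,2R)} .
\end{aligned}
$$

*Step 1: the size of $\psi$.* Since $\psi$ is odd, $|\langle\psi\rangle_R|+R|\langle\psi_X\rangle_R|\lesssim1$ for $|t|\le2R^3$. Poincaré's inequality in $X$ gives
$$
\|\psi\|_{L^2(B_R)}+R\|\psi_X\|_{L^2(B_R)}\lesssim R^2 .\tag{5}
$$

*Step 2: the size of $v$.* Let $c_R=\langle v\rangle_R(0)$. Then $|\langle v\rangle_R-c_R|\lesssim e_R/R$ for $|t|\le2R^3$. Also
$$|\langle v\rangle_R-\langle v\rangle_{2R}|\lesssim R^{1/2}\|v_X(t)\|_{L^2(R,4R)}.$$
Averaging over $|t|\le R^3$ gives $|c_R-c_{2R}|\lesssim e_R/R$. So $c_R$ has a limit $v_\infty$, and $|c_R-v_\infty|\lesssim e_R/R$. By Poincaré's inequality,
$$
\|v-v_\infty\|_{L^2(B_R)}\lesssim R,\qquad \|v-v_\infty\|_{L^2(B_R\cap\{|t|\ge R^3\})}\lesssim Re_R .\tag{6}
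$$

*Step 3: $v_\infty=0$.* Test the first equation with
$$\varphi=\rho(-X/R)\,\theta(t/R^3)\,(1-\theta(y))\,\mathbf 1_{t>0}.$$
This is smooth, because $t^2>2R$ on its support. The part of the support where $y\le2$ has area $O(R^{1/2})$, and $|\partial_t\varphi|\lesssim R^{1/2}$ there. Thus $\|\varphi_{XX}\|_{L^2}\lesssim R^{1/4}$.

Since $v\in L^2(\{y<2\})$, that part contributes $O(R^{3/4})$ to $\iint v\,\partial_t\varphi$. By (6), the part $t\ge R^3$ contributes $-v_\infty R+O(1)$. The identity $-2\iint v\,\partial_t\varphi=\iint\psi_{XX}\varphi_{XX}$ now gives $|v_\infty|R\lesssim R^{3/4}$. Hence $v_\infty=0$.

*Step 4: the energy vanishes.* We localize the flux identity used in [8]. With $\Theta=\theta(X/R)\theta(t/R^3)$,
$$
\iint v_X(\Theta v)_X+\psi_{XX}(\Theta\psi)_{XX}=-2\iint v\psi\,\partial_t\Theta .
$$
To justify this, mollify (2) in $t$ at fixed $y$, and test with $\Theta$ times the mollified $\psi$ and $v$. The commutators with $t\partial_y$ tend to zero in $L^2$ on bounded sets, because $\partial_yv$ and $\partial_y\psi$ are square integrable there.

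By (5) and (6), every term containing a derivative of $\Theta$ is $O(e_R)$. For instance, the right side is $O(R^{-3}\cdot Re_R\cdot R^2)$. Letting $R\to\infty$ gives $v_X=\psi_{XX}=0$, so $v=\psi=0$. ∎

## 3. Weak formulation and the quasi-geostrophic profile

We use the classical device of regarding functions of $(s,z)$ as functions on $\mathbb R^4\times\mathbb R$ that are radial in the first factor. On scalars, $\nabla$ and $\Delta=\partial_s^2+3s^{-1}\partial_s+\partial_z^2$ are the five-dimensional operators. Unmarked integrals are over $\Sigma=\{s>0,\ z>0,\ 1<r<b\}$ with measure $s^3ds\,dz$. Norms $\|\cdot\|_p$ of vector fields are taken over $\Omega$.

Let $\mathcal V$ be the space of pairs $\Phi=(\eta,\varphi)$ whose even and odd extensions lie in $H_0^1$ and $H_0^2$ of the five-dimensional shell, respectively. For $U=(\omega,f)$ put
$$
B(U,\Phi)=\int E\nabla\omega\cdot\nabla\eta+E\Delta f\Delta\varphi-2\eta\,\partial_zf-2\varphi\,\partial_z\omega .
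$$
The vector Laplacian of $sg\,e_\vartheta$ is $s(\Delta g)e_\vartheta$, and $\mathbf u[0,f]=\operatorname{curl}(sfe_\vartheta)$. It follows that, for $\Phi\in\mathcal V$,
$$
\int_\Omega E\nabla\mathbf u[U]:\nabla\mathbf u[\Phi]+2(e_z\times\mathbf u[U])\cdot\mathbf u[\Phi]=4\pi B(U,\Phi).
$$
In particular,
$$\|\Phi\|^2:=B(\Phi,\Phi)=E\int\big(|\nabla\eta|^2+|\nabla^2\varphi|^2\big)=\frac E{4\pi}\|\nabla\mathbf u[\Phi]\|_2^2 .$$
Every symmetric solenoidal field in $H_0^1(\Omega)$ is of the form $\mathbf u[\Phi]$. For a smooth compactly supported field, the stream function vanishes on the axis and hence near both spheres. The general case follows by density.

Put
$$Z=(b^2-s^2)^{1/2},\quad h=Z-(1-s^2)_+^{1/2},\quad b_1=\tfrac{1+b}2,\quad c_*=\tfrac18\min(1,b-1).$$
Let $G(s)$ solve Stewartson's quasi-geostrophic equation [6, (2.3b)] in the four-dimensional ball $s<b_1$:
$$
E^{1/2}h\,\Delta G=\kappa_i(G-1)+\kappa_oG,\qquad G(b_1)=0.\tag{7}
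$$
The solution exists by the Lax–Milgram lemma. It is $C^1$ and smooth off $s=1$, and $0\le G\le1$ by the maximum principle. Write
$$\alpha=1-G,\qquad m(x)=A+|x|^{1/4},\qquad M(x)=1+A|x|^{-1/4}.$$

**Lemma 3.** *The following hold for $x\le2c_*$.*

*(i) $\alpha(1)=(\gamma+o(1))A$. Locally uniformly in $\xi\ge0$,*
$$G(1+E^{1/4}\xi)\to e^{-k\xi},\qquad \alpha(1-L\xi)/\alpha(1)\to\mathcal K(\xi).$$
*Also $G\le e^{-cx/E^{1/4}}$ for $x>0$, and $G'(1)=-kE^{-1/4}G(1)+O(1)$.*

*(ii) For all $j\ge0$, $|\nabla^j\alpha|\lesssim m|x|^{-j}$ if $x<0$, and $|\nabla^jG|\lesssim|x|^{-j}$ if $x\ne0$. Moreover $|\nabla G|\lesssim E^{-1/4}$ and $|\nabla^2G|\lesssim E^{-1/2}M$.*

*(iii) $|G-G_0|\lesssim m\min(1,(L/|x|)^{7/4})$ for $x<0$.*

*Proof.* Equation (7) reads $\Delta\alpha=E^{-1/2}Q(\alpha-\alpha_0)$, with $Q=(\kappa_i+\kappa_o)/h$ and $\alpha_0=1-G_0$.

For $x>0$ we have $Q\asymp1$ and $Q=k^2+O(x)$, and $e^{-cx/E^{1/4}}$ is a supersolution of the equation for $G$. After rescaling, $G/G(1)$ converges in $C^1_{\rm loc}[0,\infty)$ to the bounded solution $e^{-k\xi}$ of the limit equation.

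For $x<0$ we follow Stewartson and write $\alpha=\alpha(1)g_1+g_2$, where $g_1$ solves the homogeneous equation and $g_1(1)=1$. The rescaled potential $L^2E^{-1/2}Q(1-L\xi)$ is $O(\xi^{-1/4})$ and tends to $\xi^{-1/4}$. Since $0\le g_1\le1$, it follows that $g_1(1-L\xi)\to\mathcal K$ in $C^1_{\rm loc}[0,\infty)$.

The function $C(1-s^2)^{1/4}$ is superharmonic and dominates $\alpha_0$. Hence $0\le g_2\lesssim|x|^{1/4}$. The rescaled equation then gives $L|g_2'|\lesssim L^{1/4}\asymp A^2$ for $|x|\le L$. Continuity of $\alpha'$ at $s=1$ becomes
$$
\alpha(1)(-\mathcal K'(0)+o(1))+O(A^2)=(1-\alpha(1))(k+o(1))LE^{-1/4}.
$$
This gives the value of $\alpha(1)$, the two limits, and $\alpha\lesssim m$ for $x<0$.

For the derivative bounds, rescale a region $|x|\asymp\lambda$ to unit size, or use a fixed ball near the axis. The equation becomes $\mathcal L\alpha=\Lambda^2(\alpha-\alpha_0)$ with a constant $\Lambda>0$. Here $\mathcal L$ is uniformly elliptic, with uniformly smooth coefficients and no term of order zero. The maximum principle with exponential barriers gives, on a smaller region and uniformly in $\Lambda$,
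$$
|\mathcal L\alpha|=\Lambda^2|\alpha-\alpha_0|\lesssim\sup|\mathcal L\alpha_0|+\sup|\alpha-\alpha_0| .
$$
The pair $(\mathcal L\alpha,\mathcal L\alpha_0)$ satisfies the same equation. Iteration bounds every $\mathcal L^j\alpha$, and hence every derivative. This proves the first two bounds in (ii).

These bounds give $|\nabla G|\lesssim E^{-1/4}$ outside $-L\le x\le E^{1/4}$. Inside that interval it follows from the rescaled $C^1$ bounds. The bound on $\nabla^2G$ and (iii) now follow from the equation. Finally, multiply the equation by $e^{-kx/E^{1/4}}$ and integrate by parts over $0<x<c_*$. This gives the formula for $G'(1)$. ∎

The same argument shows that all derivatives of $G$ are $O(E^\infty)$ for $c_*\le x\le2c_*$. From now on we replace $G$ by $\theta(x_+/c_*)G$. Then (7) holds up to $O(E^\infty)$ for all $s<b$. Put $u^G=sGe_\vartheta$.

## 4. The approximate solution

**Proposition 4.** *There is a symmetric field $u^a=\mathbf u[U^a]\in H^1(\Omega)$ satisfying the boundary conditions in (1) and*
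$$
|B(U^a,\Phi)|\lesssim\varepsilon\|\Phi\|\quad(\Phi\in\mathcal V),\qquad\|u^a\|_\infty\lesssim1,\qquad\|u^a-u^G\|_2\lesssim E^{1/4}.
$$

The proof occupies this section.

### 4.1 The interior

The Ekman fluxes at the two spheres are $\beta_i=-\frac12E^{1/2}\kappa_i\alpha$ and $\beta_o=-\frac12E^{1/2}\kappa_oG$. Put $q=(\beta_i-\beta_o)/h$. Then
$$E\Delta G=2q+O(E^\infty),\qquad |\nabla^jq|\lesssim E^{1/2}M(x)|x|^{-j}.$$
We remove the singularity of $q$ on the scale $\ell(z)=(E(z+z_0))^{1/3}$ without changing its integral. Define
$$
T(s,z)=\theta(x/\ell(z))\int_1^sq(\sigma)\sigma^3d\sigma,\qquad f^I=\beta_o+(Z-z)(q-s^{-3}\partial_sT),
$$
and $U^I=(G,f^I)$.

The function $q-s^{-3}\partial_sT$ vanishes for $|x|\le\ell$ and equals $q$ for $|x|\ge2\ell$. Consequently $f^I=\beta_o$ on the outer sphere, and $f^I=\beta_i$ on the inner sphere for $z\ge3z_0$. Also $f^I=0$ on $z=0$ for $x\ge2\ell_0$.

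Let $d=|x|+\ell(z)$. Lemma 3 and $\ell'/\ell=1/(3(z+z_0))$ give
$$
\begin{gathered}
|f^I|+d|\nabla f^I|+(z+z_0)|\partial_zf^I|\lesssim E^{1/2}M(d),\qquad |\nabla^2f^I|\lesssim E^{1/2}M(x)d^{-2},\\
|T|+|\partial_zT|\lesssim AE^{1/2}\ell^{3/4}(z+z_0)^{-1}\mathbf 1_{|x|\le2\ell}.
\end{gathered}\tag{8}
$$
Therefore
$$
E\!\int|\nabla^2f^I|^2+\frac1E\int\big(T^2+|\partial_zT|^2\big)\lesssim\int_0^b\Big(\frac{A^2E^{5/6}}{(z+z_0)^{7/6}}+\frac E{z+z_0}\Big)dz\lesssim\varepsilon^2 .\tag{9}
$$
We have $-2q-2\partial_zf^I=2s^{-3}\partial_z((Z-z)\partial_sT)$. So, for $\Phi\in\mathcal V$, $B(U^I,\Phi)=\mathcal R(\Phi)+O(E^\infty\|\Phi\|)$, where
$$
\mathcal R(\Phi)=2\iint_\Sigma\big[T\partial_s\eta-\partial_zT\,\partial_s((Z-z)\eta)\big]ds\,dz+E\int\Delta f^I\Delta\varphi .
$$
By (9), without any boundary condition on $\Phi$,
$$
|\mathcal R(\Phi)|\lesssim\varepsilon E^{1/2}(\|\eta\|_{H^1}+\|\Delta\varphi\|_{L^2}).\tag{10}
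$$

### 4.2 The Ekman layers

Let $n$ be the distance to the nearer sphere and $\mathrm{pr}$ the radial projection onto it. Put
$$
\mu=\frac zr,\quad\delta=\Big(\frac E\mu\Big)^{1/2},\quad\bar\delta=\Big(\frac E{\mu+z_0}\Big)^{1/2},\quad\zeta=\frac n\delta,\quad\theta_*=\theta\Big(\frac n{c_*\mu^2}\Big).
$$
The layers live in two disjoint sets $\mathcal N_i,\mathcal N_o$, in both of which $n\le2c_*\mu^2$. At the inner sphere we require $\mu\ge z_0$. At the outer sphere we require $\mu\ge(1-b_1^2/b^2)^{1/2}$. In both sets $\delta\lesssim\mu^2$ and $\bar\delta\le\delta\le2\bar\delta$. Upper signs refer to the inner sphere.

The Ekman profiles $W=e^{-\zeta}\cos\zeta$ and $F=\frac12e^{-\zeta}(\cos\zeta+\sin\zeta)$ satisfy
$$W'=-2F,\qquad F'''=2W,\qquad F'(0)=0.$$
Let $a=(1-\theta(\mu/z_0))\,\alpha\circ\mathrm{pr}$ in $\mathcal N_i$ and $a=-G\circ\mathrm{pr}$ in $\mathcal N_o$. Let $\tilde f=f^I-f^I\circ\mathrm{pr}$. Define
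$$
\omega^B=aW\theta_*,\qquad f^B=\pm a\delta F\theta_*,\qquad f^{\rm sl}=-\tilde f\,\theta(\zeta)\theta_*(1-\theta(\mu/z_0)),
$$
extended by zero. The term $f^{\rm sl}$ cancels the normal derivative of $f^I$ at the walls.

We bound all errors by one function $\nu$. In $\mathcal N_i$ let $\nu=(A+\mu^{1/2})\mu^{-2}$. In $\mathcal N_o$ let $\nu$ be the sum of the values of $M(x)/d$ at the point and at its projection. We claim that
$$
\mu^{-2}|a|+\mu^{-1}|\nabla a|+\delta|\nabla^2a|+|\nabla G|+|\nabla^2f^I|\lesssim\nu,\tag{11}
$$
$$
|\nabla^j\tilde f|\lesssim\nu\delta^{2-j}(1+\zeta)^3\quad(j\le2),\qquad|\partial_z\tilde f|\lesssim\mu\nu\delta(1+\zeta)^3,\tag{12}
$$
$$
E\int_{\mathcal N_i\cup\mathcal N_o}\big(\nu^2+|a|\nu/\delta\big)e^{-\zeta/4}\lesssim\varepsilon^2.\tag{13}
$$

In $\mathcal N_i$ we have $\mu^2/4\le-x\le\mu^2$, $d\asymp\mu^2$ and $E^{1/2}M(d)\asymp\delta\mu^2\nu$. Also $\partial_z(s\circ\mathrm{pr})=O(\mu)$. So (11) and (12) follow from Lemma 3 and (8). The contribution to (13) is at most
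$$CE\int_{z_0}^1(A^2+\mu)\mu^{-2}d\mu\lesssim\varepsilon^2.$$

In $\mathcal N_o$ we have $\mu\asymp1$, $\delta\asymp E^{1/2}$ and $d\asymp|x|+E^{1/3}$. Along a normal segment, $d$ varies by a factor at most $C(1+\zeta)$. Again (11) and (12) follow from Lemma 3 and (8). On each sphere $r=\text{const}$ meeting $\mathcal N_o$, the integrals of $\nu$ and $\nu^2$ are $O(AE^{-1/12})$ and $O(A^2E^{-1/2})$. The contribution to (13) is therefore $O(E^{20/21})$. This proves the claim.

To record where the wall residuals act, define
$$
[\Phi]^2=E\int e^{-n/(4\bar\delta)}\Big(|\nabla\eta|^2+\frac{\eta^2}{n^2}+|\Delta\varphi|^2+\frac{\varphi^2}{n^4}\Big),
$$
$$
N(U)^2=\int E\big(|\nabla\omega|^2+|\nabla^2f|^2\big)+E^{-1}\big(n^4|\partial_z\omega|^2+n^2|\partial_zf|^2\big).
$$
Hardy's inequalities give $[\Phi]\lesssim\|\Phi\|$ on $\mathcal V$. If $U$ is supported in $n\lesssim\bar\delta$, then Cauchy–Schwarz gives
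$$|B(U,\Phi)|\lesssim N(U)[\Phi].$$
By (12), (13) and $\mu\delta^2=E$, we have $N(0,f^{\rm sl})\lesssim\varepsilon$.

For the Ekman terms we use
$$\partial_z=\pm\mu\partial_n+r^{-1}(1-\mu^2)\partial_\mu,\qquad \Delta=\partial_n^2\pm4r^{-1}\partial_n+r^{-2}\Delta_{\mathbb S^4}.$$
Let $g=a\delta^jP(\zeta)\theta_*$, where $P$ is a combination of $e^{-\zeta}\cos\zeta$ and $e^{-\zeta}\sin\zeta$. Up to powers of $\zeta$, a tangential derivative of $\delta^jP\theta_*$ costs $\mu^{-1}$. A normal derivative of $\theta_*$ costs $\mu^{-2}$. With $\tilde\nu=\nu e^{-3\zeta/4}$, (11) therefore gives
$$
\begin{aligned}
\nabla g&=a\delta^{j-1}P'\theta_*\nabla n+O(\delta^j\tilde\nu),\\
\partial_zg&=\pm\mu a\delta^{j-1}P'\theta_*+O(\mu\delta^j\tilde\nu),\\
\Delta g&=a\delta^{j-2}P''\theta_*+O(\delta^{j-1}\tilde\nu).
\end{aligned}\tag{14}
$$
Put $g^B=\pm a\delta^{-1}F''\theta_*$. The identities for $W$ and $F$ cancel the leading terms, leaving
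$$
E\Delta\omega^B+2\partial_zf^B=O(E\tilde\nu/\delta),\quad\Delta f^B-g^B=O(\tilde\nu),\quad E\Delta g^B-2\partial_z\omega^B=O(E\tilde\nu/\delta^2).
$$
Only two derivatives of $a$ have been used. Integrating by parts and using (13),
$$
|B((\omega^B,f^B),\Phi)|\lesssim E\int_{\mathcal N_i\cup\mathcal N_o}\nu e^{-\zeta/2}\Big(\frac{|\eta|}n+|\Delta\varphi|+\frac{|\varphi|}{n^2}\Big)\lesssim\varepsilon[\Phi].
$$

### 4.3 The equator

Let $U^*=(\omega^*,f^*)=(G+\omega^B,\ f^I+f^B+f^{\rm sl})$. It satisfies the boundary conditions on the outer sphere, and on the inner sphere for $z\ge3z_0$. Also $f^*=0$ on $z=0$ for $x\ge2\ell_0$. Put
$$
\Theta=\theta\Big(\frac x{9\ell_0}\Big)\theta\Big(\frac z{3z_0}\Big),\qquad U^a=U^*+\Theta\,\big((1,0)-U^*\big).
$$
Then $U^a=(\omega^a,f^a)$ satisfies all the boundary conditions, including $f^a=0$ on $z=0$.

The support of $\Theta$ has measure $O(\ell_0z_0)$, and $n\lesssim\ell_0\asymp\bar\delta$ on it. There, (8), (12) and (14) give
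$$
\begin{aligned}
|1-\omega^*|+\ell_0|\nabla\omega^*|+z_0|\partial_z\omega^*|&\lesssim A,\\
|f^*|+\ell_0|\nabla f^*|+z_0|\partial_zf^*|&\lesssim A\ell_0 .
\end{aligned}\tag{15}
$$
Moreover $|\nabla^2(f^B+f^{\rm sl})|\lesssim A/\ell_0$ there. Together with (9), these bounds give $N(U^a-U^*)\lesssim\varepsilon$. Thus $U^{\rm wall}=U^a-U^I$ satisfies
$$
|B(U^{\rm wall},\Phi)|\lesssim\varepsilon[\Phi]\qquad(\Phi\in\mathcal V).\tag{16}
$$
With (10), this proves the residual bound in Proposition 4.

Finally, (8) gives $|f^I|+|\nabla f^I|\lesssim A$ and $\|f^I\|_{H^1}^2\lesssim E^{1/2}$. Since $|a|+\delta|\nabla a|\lesssim1$, we also have $|\mathbf u[U^{\rm wall}]|\lesssim e^{-n/(4\bar\delta)}$. As $\int_0^1\bar\delta\,d\mu\lesssim E^{1/2}$, the other two bounds follow. ∎

## 5. The error estimate and parts (a)–(c)

The energy inequality and Poincaré's inequality only bound the $L^2$ error by $E^{-9/140}$. The next lemma gains a factor $E^{1/4}$ from the Coriolis force. It is uniform up to both equators.

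Put $\mathcal X(w)=E^{1/2}\|\nabla w\|_2+E^{1/4}\|w\|_2$. Let $\|\cdot\|_*$ be the norm dual to $\|\nabla\cdot\|_2$ on solenoidal $H_0^1$ fields.

**Lemma 5.** *If $w\in H_0^1(\Omega)$ is solenoidal and*
$$\mathrm{Ro}\,w\cdot\nabla w+2e_z\times w+\nabla p-E\Delta w=\mathbf F,$$
*then*
$$
\mathcal X(w)\lesssim E^{-1/2}\|\mathbf F\|_*+|\mathrm{Ro}|E^{-9/8}\mathcal X(w)^2 .
$$

*Proof.* Testing with $w$ gives $E\|\nabla w\|_2\le\|\mathbf F\|_*$.

Extend $w$ by zero, and let $w_\lambda$ be its mollification at scale $\lambda=E^{1/4}$. Define
$$
Y=\int_0^zw_\lambda\,dz',\qquad\tilde Y=(1-\theta(n/E^{1/2}))Y .
$$
For $j\le2$ we have $\|\nabla^jY\|_2\lesssim\lambda^{-j}\|w\|_2$ and $\|\nabla^jY\|_\infty\lesssim\lambda^{-j-1}\|w\|_2$. The second bound holds because the integrated kernel is $O(\lambda^{-j-2})$ on a tube of cross-section $O(\lambda^2)$.

On each vertical line, $|Y|^2\le|z|\int|w_\lambda|^2dz'$ and $z\,dz=r\,dr$. Hence, on the strip $\Omega'=\{n\le2E^{1/2}\}$,
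$$
\|Y\|_{L^2(\Omega')}\lesssim E^{1/4}\|w\|_2 .\tag{17}
$$
It follows that $\|\nabla^2\tilde Y\|_2\lesssim E^{-3/4}\|w\|_2$.

Next, $\|w\|_{L^2(\Omega')}^2\lesssim E\|\nabla w\|_2^2$ and $\|w\|_4^2\lesssim\|w\|_2^{1/2}\|\nabla w\|_2^{3/2}$. Therefore
$$
\int_\Omega|w|^2|\nabla^2\tilde Y|\lesssim\big(E^{-1/2}\|w\|_4^2+E^{-1/4}\|\nabla w\|_2^2\big)\|w\|_2\lesssim E^{-11/8}\mathcal X(w)^2\|w\|_2 .
$$
Test the equation with $\operatorname{curl}\tilde Y$ and use $\operatorname{curl}(e_z\times w)=-\partial_zw$. This gives
$$
\Big|\int_\Omega\partial_zw\cdot\tilde Y\Big|\lesssim\big(E^{-3/4}\|\mathbf F\|_*+|\mathrm{Ro}|E^{-11/8}\mathcal X(w)^2\big)\|w\|_2 .
$$
Now write
$$
\|w\|_2^2=\int_\Omega w\cdot(w-w_\lambda)-\int_\Omega\partial_zw\cdot(Y-\tilde Y)-\int_\Omega\partial_zw\cdot\tilde Y .
$$
The first two terms are $O(E^{1/4}\|\nabla w\|_2\|w\|_2)$, the second by (17). Multiplying by $E^{1/4}/\|w\|_2$ proves the lemma. ∎

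*Existence and (4).* We seek a symmetric solution $u=u^a+w$. By averaging over the symmetry group, it suffices to use symmetric test fields, both in the equation and in $\|\cdot\|_*$.

The field $u^G\cdot\nabla u^G=-sG^2e_s$ is a gradient. So $w$ must solve the equation of Lemma 5, where $-\mathbf F$ is the linear residual of $u^a$ plus
$$
\mathrm{Ro}\operatorname{div}\big(u^a\otimes w+w\otimes u^a+u^a\otimes u^a-u^G\otimes u^G\big).
$$
Proposition 4 gives $\|\mathbf F\|_*\lesssim E^{1/2}\varepsilon+|\mathrm{Ro}|(\|w\|_2+E^{1/4})$. If $|\mathrm{Ro}|\le cE^{3/4}$ with $c$ small, we can absorb the term linear in $w$. Every solution then satisfies
$$
\mathcal X(w)\le C_1\varepsilon+C_1E^{-3/8}\mathcal X(w)^2 .
$$
Since $E^{-3/8}\varepsilon\to0$, no solution has $\mathcal X(w)=2C_1\varepsilon$ when $E$ is small.

Inverting the Stokes–Coriolis operator turns the problem into a fixed point equation. The map is compact because $H^1$ embeds compactly in $L^4$. At $\mathrm{Ro}=0$ it is constant, with value in the ball $\mathcal X<2C_1\varepsilon$. The Leray–Schauder degree, along the homotopy in $\mathrm{Ro}$, gives a solution in this ball. This proves (4).

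Write $w=\mathbf u[U^e]$, $U^e=(\omega^e,f^e)$ and $U=U^a+U^e$. We have shown that
$$
\|U^e\|\lesssim\varepsilon,\qquad\|\nabla w\|_2\lesssim E^{-9/140},\qquad\|w\|_2+\|u-u^G\|_2\lesssim E^{13/70},\tag{18}
$$
$$
4\pi B(U,\Phi)=\mathrm{Ro}\int_\Omega(u\otimes u-u^G\otimes u^G):\nabla\mathbf u[\Phi]\qquad(\Phi\in\mathcal V).\tag{19}
$$

*Uniqueness.* By (18) and interpolation, $\|u\|_3\lesssim1$. If $u+\tilde w$ is another weak solution, then $E\|\nabla\tilde w\|_2^2\lesssim|\mathrm{Ro}|\,\|u\|_3\|\nabla\tilde w\|_2^2$. So $\tilde w=0$ when $|\mathrm{Ro}|\le cE$.

*Parts (a)–(c).* The error $E^{13/70}$ is $o(E^{1/8})$, and it is also $o(AL^{1/2})=o(E^{5/28})$. We may therefore replace $u$ by $u^G$ in all three statements. Parts (b) and (c) are then Lemma 3(i). By Lemma 3(i) and (iii),
$$4\pi\int_0^b h(G-G_0)^2s^3ds=(2\pi H/k+o(1))E^{1/4},$$
which is (a). ∎

## 6. The equatorial layer: part (e)

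Use the variables $r=1+\ell_0y$ and $\mu=z_0t$. Put
$$
v_E=\frac{\omega-G(1)}{\alpha(1)},\qquad\psi_E=\frac f{\alpha(1)\ell_0}.
$$
Then $v_E=1$ and $\psi_E=\partial_y\psi_E=0$ on $y=0$. Section 4 and (18) give
$$
E\int|\nabla(\omega-G-\omega^B)|^2+|\nabla^2(f-f^B)|^2\lesssim\varepsilon^2.\tag{20}
$$
The rescaling divides this energy by $E\alpha(1)^2z_0/\ell_0\asymp\varepsilon^2$. The contribution of $G$ disappears, because $\ell_0|G'|/A\to0$. For $t>0$, the rescaled Ekman terms converge with their $y$-derivatives to
$$
(v^B,\psi^B)=(1-\theta(t))\,\theta\Big(\frac y{c_*t^2}\Big)\big(W(y\sqrt t),\ t^{-1/2}F(y\sqrt t)\big).
$$
Let $D=(\partial_y,z_0\partial_t)$. By (20) and the boundary conditions, $v_E$, $Dv_E$ and $D^j\psi_E$ for $j\le2$ are bounded in $L^2$ on bounded sets.

Let $(v,\psi)$ be any weak limit. It has the required parities and boundary values. The limiting bound from (20) does not depend on the bounded set, so $\partial_y(v-v^B)$ and $\partial_y^2(\psi-\psi^B)$ belong to $L^2$ of the quarter-plane. Removing the two cutoffs changes $\partial_yv^B$ and $\partial_y^2\psi^B$ by $L^2$ functions. Since $W+iF'=e^{-(1+i)\zeta}$, the limit satisfies (3).

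Take $\Phi=(\eta(y,t),\ell_0\varphi(y,t))$ in (19), with $\eta,\varphi\in C_c^\infty(\{y>0\})$ even and odd respectively. Its support has volume $O(E^{3/5})$. The integral of $|w|^2$ over it is $O(\ell_0^2\|\nabla w\|_2^2)=O(E^{3/5})$. So the right side of (19) is
$$O(|\mathrm{Ro}|E^{1/5})=o(AE^{4/5}).$$
The operators $z_0\partial_z$ and $\ell_0^2\Delta$ converge to $\partial_t+t\partial_y$ and $\partial_y^2$, with locally smooth convergence of their coefficients. Dividing (19) by $\alpha(1)E^{4/5}$ shows that $(v,\psi)$ solves (2).

This proves the existence statement in Theorem 1. By Section 2, the whole family converges weakly to $(V,\Psi)$.

For strong convergence, the same rescaled identity gives, for test functions supported in a fixed compact set,
$$
\Big|\iint v_E\partial_t\varphi\Big|+\Big|\iint\psi_E\partial_t\eta\Big|\lesssim\sum_{j\le2}\|D^j(\eta,\varphi)\|_\infty .
$$
Apply this to a cutoff times $e^{i(\xi y+\tau t)}$. For each $\Lambda\ge1$, the Fourier transforms of the localized $v_E,\psi_E$ are $O(\Lambda^2/|\tau|)$ on $\{|\xi|+z_0|\tau|\le\Lambda\}$. Outside that set their $L^2$ norms are $O(1/\Lambda)$, by the bounds on $Dv_E$ and $D\psi_E$. Their Fourier tails are thus uniformly small, and the family is precompact in $L^2_{\rm loc}$. Since $\alpha(1)\sim\gamma A$, part (e) follows. ∎

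## 7. The $E^{1/3}$ layer: part (d)

Put $X=x/E^{1/3}$. Fix $g\in C_c^\infty(\mathbb R\times(0,H))$, and extend it to be odd and $2H$-periodic in $z$. Using a sine series in $z$ and the Fourier transform in $X$, solve
$$\partial_X^6\chi+4\partial_z^2\chi=g .$$
The solution is smooth, odd and periodic in $z$, and Schwartz in $X$. Define
$$
\chi_E=s^{-3}\theta(4x)\chi(X,z),\qquad\Phi=(\eta,\varphi)=(2\partial_z\chi_E,\ E\Delta\chi_E).
$$
Let $\Phi^{\rm wall}=\theta(n/\bar\delta)\Phi$ and $\tilde\Phi=\Phi-\Phi^{\rm wall}\in\mathcal V$. We test (19) with $\tilde\Phi$. The main terms will have size $AE^{3/4}$.

*Step 1: the walls are negligible.* Let $\varpi$ denote any rapidly decreasing function of $X$. We have
$$|\partial_s^j\partial_z^l\eta|+E^{-1/3}|\partial_s^j\partial_z^l\varphi|\lesssim E^{-j/3}\varpi,$$
and $\varphi$ vanishes at $z=0$ and $z=H$. On the inner side of the shell $z^2\lesssim n+|x|$, and on the outer side $|z-H|\lesssim n+|x|$. In both cases it follows that $|\varphi|\lesssim(\bar\delta+n)\varpi$. Also $|\partial_z\theta(n/\bar\delta)|\lesssim(\mu+z_0)/\bar\delta$. Hence
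$$
N(\Phi^{\rm wall})^2+[\tilde\Phi]^2\lesssim E\int\bar\delta^{-2}\varpi\,e^{-n/(4\bar\delta)}\lesssim E^{3/4}.
$$
In the last integral, the inner sphere contributes $O(E^{3/4})$, from $\mu\lesssim E^{1/6}$. The outer sphere contributes $O(E^{5/6})$.

Integration by parts in $z$ and Hardy's inequalities give $|B(U^e,\Phi^{\rm wall})|\lesssim\|U^e\|N(\Phi^{\rm wall})$. With (10) and (16), we obtain
$$
B(U,\tilde\Phi)=B(U^e,\Phi)+\mathcal R(\Phi)+O(\varepsilon E^{3/8}).\tag{21}
$$
Here $\varepsilon E^{3/8}=AE^{31/40}=o(AE^{3/4})$.

*Step 2: the nonlinear term is negligible.* We have
$$|u\otimes u-u^G\otimes u^G|\lesssim|u^a-u^G|+|w|+|w|^2.$$
On each cylinder $s=\text{const}\ge\frac12$, (18) gives $\int|w|^2dz\lesssim\|w\|_2\|\nabla w\|_2\lesssim E^{17/140}$. Since $|\nabla\mathbf u[\Phi]|\lesssim E^{-1/3}\varpi$, the contribution of $\Phi$ to the integral in (19) is $O(E^{1/12}+E^{17/280})$.

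Next, $\|\nabla\mathbf u[\Phi^{\rm wall}]\|_2\lesssim E^{-1/8}$ and $|\nabla\mathbf u[\Phi^{\rm wall}]|\lesssim\ell_0/n^2$. So $\Phi^{\rm wall}$ contributes $O(E^{13/70-1/8}+\ell_0\|\nabla w\|_2^2)=O(E^{17/280})$. As $E^{17/280}=o(A)$, we conclude that $B(U,\tilde\Phi)=o(AE^{3/4})$.

*Step 3: the term containing $U^e$.* Since $-E\Delta\eta+2\partial_z\varphi=0$, integration by parts gives
$$
B(U^e,\Phi)=\int f^e\,(E^2\Delta^3+4\partial_z^2)\chi_E=E^{1/3}\iint f^eg\,dX\,dz+O(\varepsilon E^{2/3}).
$$
Indeed, every term other than $s^{-3}g$ has a factor $E^2$ and at most five $s$-derivatives on $\chi$. Moving up to two of them onto $f^e$ bounds it by $CE^2\|f^e\|_{H^2}E^{-5/6}$. The periodic copies of $g$ lie outside $\Sigma$ for small $E$.

*Step 4: the limit.* Divide $f^I$ and $E^{-1/3}T$ by $\gamma AE^{5/12}=\gamma E^{19/42}$. By Lemma 3 they converge, smoothly off $X=0$, to
$$
f_\infty=\Big(1-\frac zH\Big)S_0-(H-z)\partial_XT_\infty,\qquad T_\infty=\frac{\theta(X/z^{1/3})}H\int_0^XS_0 .
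$$
By (8), the rescaled $|T|+|\partial_zT|$ is $O(z^{-3/4})$. The rescaled $\Delta f^I$ is $O((1+|X|^{-1/4})(|X|+z^{1/3})^{-2})$. Dominated convergence gives
$$
\begin{aligned}
\frac{\mathcal R(\Phi)}{\gamma AE^{3/4}}&\to\iint-4\,\partial_z\big((H-z)T_\infty\big)\,\partial_X\partial_z\chi+\partial_X^2f_\infty\,\partial_X^4\chi\\
&=\iint f_\infty g+4\int_{\mathbb R} S_0\,\partial_z\chi(X,0)\,dX .
\end{aligned}
$$
In the last line we integrated by parts, using that $(H-z)T_\infty$ vanishes at $z=0$ and $z=H$.

On the support of $g$ we have $f=f^e+f^I+O(E^\infty)$. So (21) and Steps 2 and 3 give
$$
\frac1{\gamma E^{19/42}}\iint fg\,dX\,dz\to-4\int_{\mathbb R} S_0\,\partial_z\chi(X,0)\,dX=\iint Sg\,dX\,dz .
$$
The last equality is Green's formula in $z$ at each frequency: $S$ solves $\partial_X^6S+4\partial_z^2S=0$ with boundary values $S_0$ and $0$. ∎

## 8. The torque: part (f)

Let $\mathrm{Ro}=0$ and $J(\omega,f)=(\omega,-f)$. Green's formula gives $\mathcal T/4\pi=B(U,JU^a)$. The form $B(\cdot,J\cdot)$ is symmetric on pairs whose second component vanishes on $\partial\Sigma$. Hence
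$$B(U^e,JU^a)=B(U^a,JU^e)=O(\varepsilon^2),$$
and so
$$
\frac{\mathcal T}{4\pi}=\int\big(E|\nabla\omega^a|^2-E|\Delta f^a|^2+4f^a\partial_z\omega^a\big)+O(\varepsilon^2).
$$
By the bounds in Section 4.3, we may replace $U^a$ by $U^*$ here. The term $E\int|\Delta(f^I+f^{\rm sl})|^2$ is $O(\varepsilon^2)$. Apart from $E|\nabla G|^2$, the remaining terms are supported in $\mathcal N_i\cup\mathcal N_o$.

In these sets $|1-\theta_*|\lesssim\zeta\delta/\mu^2$, and (12) gives
$$f^*=\pm a\delta(F-\tfrac12)+O(\delta^2\nu(1+\zeta)^3).$$
For $z_0\le\mu\le3z_0$ this holds because each term is itself $O(\delta^2\nu)$. By (11) and (14), the remaining integrand is
$$
\frac{Ea^2}{\delta^2}\Big(W'^2-F''^2+4(F-\tfrac12)W'\Big)+O\Big(E\big(\nu^2+|a|\nu/\delta\big)e^{-\zeta/4}\Big).
$$
The error is controlled by (13). So are the errors from freezing the volume element at the wall and extending the $\zeta$-integral to infinity. The first bracket has integral $\frac34-\frac14+\frac12=1$.

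Arc length on either sphere is $ds/\mu$. Removing the cutoff from $a$ costs $O(E^{1/2}A^2\ell_0^{3/4})=O(\varepsilon^2)$. Thus
$$
\frac{\mathcal T}{4\pi}=\int_0^b\big[EhG'^2+E^{1/2}(\kappa_i\alpha^2+\kappa_oG^2)\big]s^3ds+O(\varepsilon^2).
$$
Multiply (7) by $E^{1/2}s^3\alpha$ and integrate by parts. Lemma 3 gives $E\int_0^b|h'\alpha G'|\,ds\lesssim E^{13/14}$. Therefore
$$
\frac{\mathcal T}{4\pi}=E^{1/2}\int_0^b\kappa_oG\,s^3ds+O(E^{61/70}).\tag{22}
$$
By Lemma 3(iii), replacing $G$ by $G_0$ on $s<1$ changes the right side by $O(E^{1/2}AL)=O(E^{23/28})$. On $s>1$, equation (7) and Lemma 3 give
$$
\int_1^b\kappa_oG\,s^3ds=-E^{1/2}HG'(1)+O(E^{1/2}|\log E|)=HkE^{1/4}\big(1-(\gamma+o(1))A\big).
$$
Since $Hk=(bH)^{1/4}$, this proves (f) and completes the proof of Theorem 2. ∎
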